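# A proof of Vergne's conjecture and a counterexample to the Grunewald–O'Halloran conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no complex nilpotent Lie algebra of dimension at least 2 is rigid in the variety of all Lie algebra laws. This is Vergne's conjecture. We then disprove the stronger conjecture of Grunewald and O'Halloran. In dimension 27 and in every dimension $n\ge 30$, we construct an explicit nilpotent Lie algebra that is not a degeneration of any other Lie algebra. It lies on an irreducible component of the variety of Lie algebras that consists entirely of nilpotent algebras.

## 1. Introduction

All Lie algebras are finite-dimensional and complex. Let $E=\mathbb C^n$, and let $\mathcal L_n\subset\operatorname{Hom}(\Lambda^2E,E)$ be the variety of Lie brackets on $E$. The $\mathrm{GL}(E)$-orbit $O(\mu)$ of a bracket $\mu$ is its isomorphism class. The bracket $\mu$ is *rigid* if $O(\mu)$ is open in $\mathcal L_n$. It is a *degeneration* of $\nu$ if $\mu\in\overline{O(\nu)}$. We settle the following two conjectures, in which $n\ge2$.

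**Vergne's conjecture** (going back to [V], 1970). No nilpotent Lie algebra is rigid in $\mathcal L_n$.

**The Grunewald–O'Halloran conjecture** ([GO], 1993). Every nilpotent Lie algebra is a degeneration of a non-isomorphic Lie algebra.

The second conjecture implies the first.

### Previous results

Carles [C] proved that a nilpotent Lie algebra is not rigid if it, or one of its ideals of codimension one, has a nonzero semisimple derivation. This leaves the case in which the algebra and all these ideals have only nilpotent derivations. Further results concern special classes, such as filiform algebras of low dimension [TV] and a 13-dimensional example not covered by Carles's theorem [HTV]. See also [BT].

Herrera-Granada and Tirao proved the Grunewald–O'Halloran conjecture for algebras with a nonzero semisimple derivation and for $n\le7$ [HT1], and for filiform algebras of dimension 8 [HT2]. Most filiform algebras of dimension 9 are treated in [HMV]. An analogue for Leibniz algebras is false [IKV]. For Lie algebras, both statements are still presented as conjectures in the 2026 paper [BBR], as is Vergne's in [AA].

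### New results

Let $I$ be an ideal of codimension one in $\mathfrak g=(E,\mu)$, and fix $x\notin I$. For $D\in\operatorname{Der}I$, define an alternating map $\varphi_D$ by
$$\varphi_D(x,y)=Dy,\qquad \varphi_D(y,y')=0\qquad(y,y'\in I).$$
Then $\mu+\varphi_D$ is a Lie bracket, namely the extension of $I$ by the derivation $\operatorname{ad}x|_I+D$. These deformations appear in [GO].

**Theorem A.** *Let $\mathfrak g=(E,\mu)$ have nonzero centre and satisfy $\dim\mathfrak g/[\mathfrak g,\mathfrak g]\ge2$. Then there are an ideal $I$ of codimension one and $D\in\operatorname{Der}I$ such that $\mu+t\varphi_D\not\cong\mu$ for all but finitely many $t\in\mathbb C$. In particular, $\mathfrak g$ is not rigid.*

Every nilpotent Lie algebra of dimension at least 2 satisfies both hypotheses, so **Vergne's conjecture is true**. Neither hypothesis can be dropped, as the rigid algebras $\mathfrak{gl}_2$ and $\mathfrak{aff}_1\oplus\mathfrak{aff}_1$ show.

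For the second result, let $W$ have basis $w_0,\dots,w_{h-1}$, and put
$$\gamma(t)=w_0+tw_1+\dots+t^{h-1}w_{h-1}.$$
Let $L_{k,h}$ have a basis consisting of $a_i,b_i,c_i$ $(1\le i\le k)$ and $w_0,\dots,w_{h-1}$. Up to antisymmetry, its nonzero brackets of basis vectors are
$$[a_i,b_i]=c_i,\quad [a_i,c_i]=\gamma(3i-2),\quad [c_i,b_i]=\gamma(3i-1),\quad [b_i,a_{i+1}]=\gamma(3i),$$
where $a_{k+1}=a_1$.

**Theorem B.** *Let $h\ge6$, $2k\ge h+8$ and $n=3k+h$. Then $L_{k,h}$ is a nilpotent Lie algebra of class 3 with the following properties.*

1. *It is a smooth point of $\mathcal L_n$. The unique irreducible component through it consists of nilpotent Lie algebras of class at most 3.*
2. *It is not a degeneration of any non-isomorphic Lie algebra.*

The pair $(k,h)=(7,6)$ gives $n=27$. The pairs with $k\ge8$ and $h\in\{6,7,8\}$ give every $n\ge30$. Thus **the Grunewald–O'Halloran conjecture is false** in all these dimensions. We do not claim that 27 is minimal.

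### Method

Our starting point is the approach of Kaygorodov, Khrypchenko and Lopes [KKL] to nilpotent algebras with no Jacobi identity. They sweep out a variety by base changes of a linear space of extension data. They impose a chain of products that leaves only the unavoidable central automorphisms, and they compare the extension parameters with the orbits.

Theorem B adapts this approach to Lie algebras, using central extensions of a sum of Heisenberg algebras and a closed chain of brackets. Detecting a component by its tangent space is classical, compare [IE].

Theorem A compares an orbit with all the linear families $\mu+\varphi_D$ at once. A height bound from commutative algebra shows that rigidity would force all ideals of codimension one to be isomorphic. The determinant of this family of ideals then gives a contradiction.

### Conventions

We write the action as $\mu^s(x,y)=s^{-1}\mu(sx,sy)$. Its derivative at $s=1$ is
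$$\delta f(x,y)=[fx,y]+[x,fy]-f[x,y],\qquad f\in\operatorname{End}E.$$
We use the following standard facts (see [NR]). The orbit $O(\mu)$ is smooth and open in its closure, and its Zariski and Euclidean closures agree. It has dimension $n^2-\dim\operatorname{Der}\mathfrak g$, and its tangent space at $\mu$ is $B^2(\mathfrak g,\mathfrak g)=\operatorname{im}\delta$. The Zariski tangent space $T_\mu\mathcal L_n$ is contained in the space $Z^2(\mathfrak g,\mathfrak g)$ of alternating maps $\varphi$ satisfying
$$\sum_{\rm cyc}\big([x,\varphi(y,z)]+\varphi(x,[y,z])\big)=0.\tag{1}$$

## 2. Proof of Theorem A

Put $\mathfrak g'=[\mathfrak g,\mathfrak g]$, $V=\mathfrak g/\mathfrak g'$, $r=\dim V\ge2$ and $z=\dim Z(\mathfrak g)\ge1$. We regard $V^*$ as a subspace of $\mathfrak g^*$. The ideals of codimension one are exactly the spaces $\ker\xi$ with $[\xi]\in\mathbb P(V^*)$.

### 2.1. A lower bound for outer derivations

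We use the determinantal height bound ([EN]; [M, Theorem 13.10]): over a Noetherian ring, every prime minimal over the ideal of $p\times p$ minors of a $p\times q$ matrix, where $p\le q$, has height at most $q-p+1$.

**Lemma 1.** $\dim H^1(\mathfrak g,\mathfrak g)\ge z+r-1$.

*Proof.* Let $N$ be the centralizer of $\mathfrak g'$ in $\mathfrak g$. It is a module over the abelian Lie algebra $V$, and $H^0(V,N)=Z(\mathfrak g)$.

A 1-cocycle $V\to N$ gives a derivation of $\mathfrak g$ that vanishes on $\mathfrak g'$. If this derivation is $\operatorname{ad}y$, then $y\in N$. Hence $H^1(V,N)$ embeds in $H^1(\mathfrak g,\mathfrak g)$. Put $q=\dim H^1(V,N)$.

Let $S=\operatorname{Sym}V$ act on $N^*$ by transposition. The dual of the complex $\operatorname{Hom}(\Lambda^\bullet V,N)$ is the Koszul complex of $N^*$, so
$$H^i(V,N)^*\cong\operatorname{Tor}_i^S(\mathbb C,N^*).$$
Let $R$ be the localization of $S$ at the origin, and let $M=R\otimes_SN^*$. Then $M$ has finite length, and its minimal presentation has the form
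$$R^q\longrightarrow R^z\longrightarrow M\longrightarrow0.$$
Since $z\ge1$, we have $M\ne0$. The $z\times z$ minors of the presentation matrix cut out the support of $M$, which is the closed point. So they generate an ideal of height $r$, and in particular $q\ge z$. The height bound gives $r\le q-z+1$. ∎

### 2.2. Moving an ideal of codimension one

For the rest of Section 2, suppose that the conclusion of Theorem A fails for $\mathfrak g$.

Fix any $0\ne\xi\in V^*$. Put $I=\ker\xi$, and choose $x$ with $\xi(x)=1$. Consider the affine space
$$\mathcal A_I=\{\mu+\varphi_D:D\in\operatorname{Der}I\}.$$
By our assumption, each line of $\mathcal A_I$ through $\mu$ has infinitely many points in $O(\mu)$. Therefore $\mathcal A_I\subset\overline{O(\mu)}$. It follows that
$$\mathcal A_I\cap O(\mu)\text{ is open in }\mathcal A_I,\qquad \varphi_D\in B^2(\mathfrak g,\mathfrak g)\ \text{ for all }D\in\operatorname{Der}I.\tag{2}$$

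**Lemma 2.** *For every $\eta\in(I/\mathfrak g')^*$ there are $f\in\operatorname{End}\mathfrak g$ and $D\in\operatorname{Der}I$ such that $\delta f=\varphi_D$ and $\xi\circ f|_I=\eta$.*

*Proof.* Let $H=H^1(I,\mathfrak g)$. This is the space of derivations $u:I\to\mathfrak g$ modulo the maps $\operatorname{ad}v|_I$ with $v\in\mathfrak g$. The element $x$ acts on these derivations, and on $H$, by
$$(Tu)(y)=[x,u(y)]-u([x,y]).$$

*Step 1: $\dim H/TH\ge r-1$.* We spell out the part of the Hochschild–Serre sequence that we need. If $u\in\operatorname{Der}\mathfrak g$, then $T(u|_I)=-\operatorname{ad}(ux)|_I$. So restriction gives a map
$$H^1(\mathfrak g,\mathfrak g)\longrightarrow\ker(T|_H).$$
A class in its kernel is represented by a derivation $u$ that vanishes on $I$. Such a derivation is determined by $u(x)$, which lies in the centralizer $\mathfrak c$ of $I$ in $\mathfrak g$. If $u(x)=[x,v]$ with $v\in\mathfrak c$, then $u=-\operatorname{ad}v$. Thus the kernel has dimension at most
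$$\dim\mathfrak c/[x,\mathfrak c]=\dim\ker(\operatorname{ad}x|_{\mathfrak c})=z.$$
By Lemma 1, $\dim H/TH=\dim\ker(T|_H)\ge r-1$.

*Step 2: projection to $\mathfrak g/I$.* Define
$$\pi:H\to(I/[I,I])^*,\qquad \pi([u])=\xi\circ u.$$
This is well defined because $\xi$ kills all brackets. It commutes with $T$ if $T$ acts on the target by $\lambda\mapsto-\lambda\circ\operatorname{ad}x$.

We claim that $\ker\pi\subset TH$. If $\xi\circ u=0$, then $u\in\operatorname{Der}I$, so (2) gives $\varphi_u=\delta f$ for some $f$. Evaluating on $I\times I$ shows that $f|_I$ is a derivation $I\to\mathfrak g$. Evaluating at $(x,y)$ with $y\in I$ gives
$$u(y)=[fx,y]+T(f|_I)(y).$$
Hence $[u]=T[f|_I]$, which proves the claim.

*Step 3: comparison of dimensions.* Let $K=\pi(H)$. By Step 2, $K/TK\cong H/TH$. By Step 1,
$$\dim\ker(T|_K)=\dim K/TK\ge r-1.$$
Since $\mathfrak g'=[I,I]+[x,I]$, the kernel of $T$ on the whole of $(I/[I,I])^*$ is $(I/\mathfrak g')^*$. This has dimension exactly $r-1$. Consequently $(I/\mathfrak g')^*\subset K$.

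Given $\eta$, we can therefore choose a derivation $u:I\to\mathfrak g$ with $\xi\circ u=\eta$. Extend it to $f\in\operatorname{End}\mathfrak g$ by $f(x)=0$. Then $\delta f$ vanishes on $I\times I$, and $\delta f(x,y)=(Tu)(y)$ for $y\in I$. Moreover $\xi((Tu)(y))=-\eta([x,y])=0$. So $D=Tu$ is a derivation of $I$, and $\delta f=\varphi_D$. ∎

**Lemma 3.** *All ideals of codimension one in $\mathfrak g$ are isomorphic to a single Lie algebra $I_0$. Near each point of $\mathbb P(V^*)$, one can choose isomorphisms $I_0\to\ker\xi$ that depend holomorphically on $[\xi]$.*

*Proof.* Fix $I=\ker\xi$ as above. The orbit map $\mathrm{GL}(E)\to O(\mu)$ is a submersion. By (2), $\mathcal A_I\cap O(\mu)$ is a complex submanifold of $O(\mu)$, with tangent space $\{\varphi_D:D\in\operatorname{Der}I\}$ at $\mu$. Its preimage
$$Y=\{s\in\mathrm{GL}(E):\mu^s\in\mathcal A_I\}$$
is therefore a complex manifold, and
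$$T_1Y=\{f:\delta f=\varphi_D\text{ for some }D\in\operatorname{Der}I\}.$$

For $s\in Y$, the space $I$ is an ideal of $(E,\mu^s)$ and carries its original bracket. The map $s:(E,\mu^s)\to\mathfrak g$ is an isomorphism. So $s(I)$ is an ideal of $\mathfrak g$, and $s|_I:I\to s(I)$ is an isomorphism of Lie algebras. We obtain a holomorphic map
$$\sigma:Y\to\mathbb P(V^*),\qquad s\mapsto[\xi\circ s^{-1}].$$
Identify the tangent space at $[\xi]$ with $V^*/\mathbb C\xi=(I/\mathfrak g')^*$. The derivative of $\sigma$ at $1$ is then $f\mapsto-\xi\circ f|_I$, which is surjective by Lemma 2.

Hence $\sigma$ has a holomorphic section near $[\xi]$. This section gives holomorphically varying isomorphisms from $I$ to all nearby ideals. Since $\xi$ was arbitrary, each isomorphism class of ideals is open in $\mathbb P(V^*)$. By connectedness there is only one class. ∎

### 2.3. The contradiction

**Lemma 4.** *The algebra $I_0$ has a derivation of nonzero trace.*

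*Proof.* Suppose not. Then the determinant is trivial on the identity component of the algebraic group $\operatorname{Aut}I_0$. So there is $m\ge1$ with $(\det s)^m=1$ for all $s\in\operatorname{Aut}I_0$.

Fix a basis $y_1,\dots,y_{n-1}$ of $I_0$ and a volume form $\Omega$ on $\mathfrak g$. For $0\ne\xi\in V^*$, choose an isomorphism $j:I_0\to\ker\xi$. There is a unique $c\in\mathbb C^\times$ with
$$\xi=c\,\Omega(jy_1,\dots,jy_{n-1},\,\cdot\,).$$
Changing $j$ multiplies $c$ by an $m$-th root of unity, so $F(\xi)=c^m$ is well defined.

By Lemma 3, $F$ is holomorphic on $V^*\setminus\{0\}$. It has no zeros, and $F(t\xi)=t^mF(\xi)$. Since $r\ge2$, Hartogs' theorem extends $1/F$ holomorphically across $0$. But $1/F(t\xi)=t^{-m}/F(\xi)$ is unbounded as $t\to0$, a contradiction. ∎

Now let $\tau(y)=\operatorname{tr}\operatorname{ad}y$, so that $\tau\in V^*$. For any ideal $J$ and any $y\in J$, we have $\operatorname{tr}(\operatorname{ad}y|_J)=\tau(y)$. If $\tau\ne0$, then $\ker\tau$ is unimodular and no other ideal of codimension one is. As $r\ge2$, this contradicts Lemma 3. So $\mathfrak g$ is unimodular.

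Take any ideal $I$ of codimension one. By Lemma 4, there is $D\in\operatorname{Der}I$ with $\operatorname{tr}D\ne0$. For the bracket $\mu+t\varphi_D$, the operator $\operatorname{ad}x$ has trace $t\operatorname{tr}D$. For every $t\ne0$ this bracket is not unimodular, so it is not isomorphic to $\mu$. This contradicts the assumption made in §2.2 and proves the first assertion of Theorem A.

An open orbit would contain all but finitely many points of any line in $\mathcal L_n$ through $\mu$. Hence $\mathfrak g$ is not rigid. ∎

## 3. Proof of Theorem B

### 3.1. Notation

Write $L=L_{k,h}$, and read block indices modulo $k$. Put
$$U_i=\langle a_i,b_i\rangle,\qquad H_i=\langle a_i,b_i,c_i\rangle,\qquad U=\bigoplus_iU_i.$$
Let $Q=\bigoplus_iH_i$ be the direct sum of Heisenberg algebras with $[a_i,b_i]_Q=c_i$, and let $Q'=\langle c_1,\dots,c_k\rangle$. Then $L=Q\oplus W$ as a vector space, $W$ is central, and
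$$[x,y]=[x,y]_Q+\theta(x,y)\qquad(x,y\in Q)$$
for an alternating map $\theta:Q\times Q\to W$.

We call the basis vectors of $Q$ *vertices* and arrange them in the cycle
$$a_1,\ c_1,\ b_1,\ a_2,\ c_2,\ b_2,\ \dots,\ a_k,\ c_k,\ b_k.$$
We call $a_i$ and $b_i$ *partners*; they are not adjacent. For $v\in Q$ and a vertex $l$, we write $v_l$ for the coefficient of $l$ in $v$.

For vertices $x,y$, we have $\theta(x,y)=0$ unless $x$ and $y$ are adjacent. Each edge $\{x,y\}$ has its own parameter $t\in\{1,\dots,3k\}$, and $\theta(x,y)=\pm\gamma(t)$. We call $\gamma(t)$ its *edge vector*.

The only neighbours of $c_i$ are $a_i$ and $b_i$. Hence $\sum_{\rm cyc}\theta(x,[y,z]_Q)=0$, that is, $\theta$ lies in the space
$$P=Z^2(Q,W)$$
of cocycles with trivial coefficients. So $L$ is a central extension of $Q$, and it is nilpotent of class 3.

We use two facts repeatedly.

* **(F1)** Any $h$ distinct edge vectors are linearly independent, by Vandermonde's determinant. In particular, any six are.
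* **(F2)** An endomorphism of $W$ that has $h+1$ distinct edge vectors as eigenvectors is scalar. Indeed, $h$ of them form a basis, in which the last one has all coordinates nonzero.

By (F1), $Z(L)=W$ and $[L,L]=Q'\oplus W$. Let $\mathcal H$ be the space of linear maps $L\to W$ that vanish on $Q'\oplus W$.

### 3.2. Derivations

**Lemma 5.** *We have $\operatorname{Der}L=\operatorname{ad}U\oplus\mathcal H$, of dimension $2k(h+1)$. Every central extension of $Q$ by $W$ has a derivation algebra of at least this dimension.*

*Proof.* In any such extension, $\operatorname{ad}U$ and $\mathcal H$ consist of derivations. Nonzero elements of $U$ act nontrivially on the quotient $Q$, whereas $\mathcal H$ acts trivially on it. This gives the lower bound $2k+2kh$.

Let $D\in\operatorname{Der}L$. It preserves $W=Z(L)$ and induces $\bar D\in\operatorname{Der}Q$. For distinct vertices $x,y$ that are not partners,
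$$D\theta(x,y)=\theta(\bar Dx,y)+\theta(x,\bar Dy).\tag{3}$$
If $x$ and $y$ are also nonadjacent, (3) is a relation among four distinct edge vectors. In that case $(\bar Dx)_l=0$ for both neighbours $l$ of $y$.

Every vertex $l\ne x$ has a neighbour $y$ of this kind, unless $x\in\{a_i,b_i\}$ and $l=c_i$. Indeed, if $l$ is not adjacent to $x$, take a neighbour of $l$ at distance at least 3 from $x$. If $l$ is adjacent to $x$, take its other neighbour.

The exceptional coefficients can be removed by subtracting an element of $\operatorname{ad}U$. So we may assume that $\bar Dx=d_xx$ for every vertex $x$. By (3) and (F2), $D|_W$ is a scalar $d$, and $d_x+d_y=d$ on every edge. Since $d_{c_i}=d_{a_i}+d_{b_i}$, we get $d_{a_i}=d_{b_i}=d/3$. The edge $\{b_i,a_{i+1}\}$ then gives $2d/3=d$.

Thus $d=0$ and $\bar D=0$. So $D$ takes values in the centre $W$. It therefore kills $[L,L]$ and belongs to $\mathcal H$. ∎

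### 3.3. A normal form for cocycles of $Q$

Let $Q_i=\bigoplus_{j\ne i}H_j$. For $\alpha\in Z^2(Q,Q)$, let $\alpha^i$ be its $H_i$-component, and define
$$\Delta_i(x)y=\alpha^i(x,y)\qquad(x\in Q_i,\ y\in H_i).$$

**Lemma 6.** *Every $\alpha\in Z^2(Q,Q)$ is cohomologous to a cocycle that satisfies the following for all $i$.*

* **(N1)** $\alpha(a_i,b_i)=0$.
* **(N2)** *For $x\in Q_i$, the map $\Delta_i(x)$ is a derivation of $H_i$ that preserves $U_i$ and $\mathbb Cc_i$.*
* **(N3)** $\alpha^i(Q_i,Q_i)\subset\mathbb Cc_i$.

*Proof.* In this proof, brackets and coboundaries are those of $Q$. Each $\alpha^i$ is a cocycle, and we may modify it separately by $\delta f$ with $f:Q\to H_i$.

Identity (1) on $Q_i\times H_i\times H_i$ says that $\Delta_i(x)$ is a derivation. Every derivation of $H_i$ preserves $\mathbb Cc_i$, and is uniquely the sum of an inner derivation and a derivation preserving $U_i$. If $f(H_i)=0$, adding $\delta f$ changes $\Delta_i(x)$ by $\operatorname{ad}f(x)$. So we can arrange (N2).

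For $x,x'\in Q_i$ and $y\in H_i$, identity (1) reads
$$[y,\alpha^i(x,x')]=\Delta_i([x,x'])y.$$
This derivation of $H_i$ is inner and preserves $U_i$, so it is zero. This proves (N3).

Finally, define $f(U)=0$ and $f(c_j)=\alpha^i(a_j,b_j)$ for all $j$. Adding $\delta f$ makes $\alpha^i$ vanish on every pair $(a_j,b_j)$. By (N3), $f(Q_i)\subset\mathbb Cc_i$, so this change preserves (N2) and (N3). ∎

### 3.4. The tangent space

We regard elements of $P$ as alternating maps $L\times L\to W$ that vanish when an argument lies in $W$. Then $P\subset Z^2(L,L)$.

**Proposition 7.** $Z^2(L,L)=B^2(L,L)+P$.

*Proof.* Let $\varphi\in Z^2(L,L)$. We modify it by coboundaries until it lies in $P$.

**Step 1: reduction to $Q$.** For $w\in W$, identity (1) says that $\varphi(\cdot,w)$ is a derivation of $L$. Also $\delta f(\cdot,w)=-\operatorname{ad}f(w)$ for every $f\in\operatorname{End}L$. By Lemma 5, we may therefore assume that
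$$\varphi(\cdot,w)\in\mathcal H\quad\text{for all }w\in W.\tag{4}$$
Then $\varphi(W,W)=0$. For $x,y\in Q$ and $w\in W$, write
$$\varphi(x,w)=\rho(x)w,\qquad\varphi(x,y)=\alpha(x,y)+\psi(x,y).$$
Here $\rho:Q\to\operatorname{End}W$ vanishes on $Q'$, the map $\alpha$ takes values in $Q$, and $\psi$ takes values in $W$.

For arguments in $Q$, the $Q$-component of (1) says that $\alpha\in Z^2(Q,Q)$. The $W$-component is
$$\sum_{\rm cyc}\big(\theta(x,\alpha(y,z))+\rho(x)\theta(y,z)+\psi(x,[y,z]_Q)\big)=0.\tag{5}$$
Adding $\delta f$, with $f(Q)\subset Q$ and $f(W)=0$, preserves (4) and $\rho$, and changes $\alpha$ by an arbitrary coboundary of $Q$. So we may impose (N1)–(N3) without changing $\rho$.

Call a triple of distinct vertices *admissible* if it contains no pair of partners, or if it equals $\{a_i,b_i,c_i\}$ for some $i$. For an admissible triple the $\psi$-terms in (5) vanish, leaving
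$$\sum_{\rm cyc}\big(\theta(x,\alpha(y,z))+\rho(x)\theta(y,z)\big)=0.\tag{6}$$

**Step 2: making every $\rho(x)$ scalar.** Fix $i$. Let $x\in\{a_i,b_i\}$ and $j\notin\{i-1,i,i+1\}$.

The triple $(x,a_j,a_{j+1})$ is admissible and has no adjacent pair. For this triple, (6) is a relation among six distinct edge vectors. The coefficient of the edge $\{b_j,a_{j+1}\}$ gives $\alpha(x,a_j)_{b_j}=0$. In the same way, the triple $(x,b_j,b_{j-1})$ gives $\alpha(x,b_j)_{a_j}=0$. Together with (N2), this shows that $\Delta_j(x)$ is diagonal in the basis $a_j,b_j,c_j$.

Now let $y\in\{a_j,b_j\}$. For the triple $(x,y,c_j)$, equation (6) is
$$\rho(x)\theta(y,c_j)+\theta(x,\alpha(y,c_j))-\theta(y,\alpha(x,c_j))+\theta(c_j,\alpha(x,y))=0.$$
We have $\theta(H_i,H_j)=0$, and $\theta(H_p,c_q)=0$ whenever $p\ne q$. By (N3), the second term therefore equals $\alpha(y,c_j)_{c_i}\,\theta(x,c_i)$. For the same reason, only the $H_j$-component of $\alpha$ contributes to the last two terms. Since $\Delta_j(x)$ is diagonal, both are multiples of $\theta(y,c_j)$.

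Let $J_i$ be the set of parameters of the edges $\{y,c_j\}$ just considered. Then
$$|J_i|=2(k-3)\ge h+2.$$
If $\theta(y,c_j)=\varepsilon\gamma(t)$ with $\varepsilon=\pm1$, put $\omega(t)=\varepsilon\,\alpha(y,c_j)_{c_i}$. We have shown that
$$\rho(x)\gamma(t)+\omega(t)\,\theta(x,c_i)\in\mathbb C\gamma(t)\qquad(t\in J_i).\tag{7}$$
The function $\omega$ is the same for $x=a_i$ and for $x=b_i$.

Write $\theta(x,c_i)=\pm\gamma(t_x)$. The parameters $t_{a_i}$ and $t_{b_i}$ are distinct and lie outside $J_i$. Apply to (7) the functional $w_1^*-tw_0^*$, which kills $\gamma(t)$. This gives polynomials $G_x$ of degree at most $h$ such that
$$(t-t_x)\,\omega(t)=G_x(t)\qquad(t\in J_i).$$
The polynomials $(t-t_{b_i})G_{a_i}$ and $(t-t_{a_i})G_{b_i}$ have degree at most $h+1$ and agree on $J_i$, so they are equal. Hence $t-t_{a_i}$ divides $G_{a_i}$, and $\omega$ agrees on $J_i$ with a polynomial of degree at most $h-1$. In other words, there is $\ell_i\in W^*$ with $\omega(t)=\ell_i(\gamma(t))$ for all $t\in J_i$.

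Do this for every $i$, and define
$$f(Q)=0,\qquad f(w)=\sum_i\ell_i(w)c_i\quad(w\in W).$$
Adding $\delta f$ preserves (4), because $\operatorname{ad}c_i\in\mathcal H$. For $x\in\{a_i,b_i\}$, it replaces $\rho(x)$ by
$$w\mapsto\rho(x)w+\ell_i(w)\theta(x,c_i).$$
This map is scalar by (7) and (F2). We now impose (N1)–(N3) again, which does not change $\rho$. From here on we regard each $\rho(x)$ as a number.

**Step 3: $\alpha=0$ and $\rho=0$.** Equation (6) now involves only the edge vectors of edges that meet $\{x,y,z\}$. There are at most six of these, so we may compare coefficients. For every admissible triple $\{x,y,z\}$ we obtain two rules.

* **(R1)** If $l$ is a neighbour of $z$ and $l\notin\{x,y\}$, then $\alpha(x,y)_l=0$.
* **(R2)** If $y$ and $z$ are adjacent, then $\alpha(x,y)_y+\alpha(x,z)_z=\rho(x)$.

They come from the edges $\{z,l\}$ and $\{y,z\}$ respectively.

We claim that $\alpha(x,y)\in\langle x,y\rangle$ for all distinct vertices $x,y$. By (N1), we may assume that they are not partners. Let $l\notin\{x,y\}$ be a vertex, say in $H_j$. There are three cases.

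* *Neither $x$ nor $y$ lies in $H_j$.* Apply (R1) with $z$ a neighbour of $l$ in $H_j$.
* *Both lie in $H_j$.* Then one of them is $c_j$, so $l\in\{a_j,b_j\}$. Apply (R1) with $z$ the neighbour of $l$ outside $H_j$.
* *Exactly one, say $y$, lies in $H_j$.* By (N2), $\alpha(x,y)_l=0$ unless $\{y,l\}=\{a_j,b_j\}$. In that case apply (R1) with $z=c_j$.

This proves the claim. Put $\lambda_x(y)=\alpha(x,y)_y$, so that
$$\alpha(x,y)=\lambda_x(y)\,y-\lambda_y(x)\,x.$$

Let $x$ be a vertex outside $H_j$. By (N2) and (R2),
$$\lambda_x(c_j)=\lambda_x(a_j)+\lambda_x(b_j),\qquad
\lambda_x(a_j)+\lambda_x(c_j)=\lambda_x(b_j)+\lambda_x(c_j)=\rho(x).$$
Thus $\lambda_x(a_j)=\lambda_x(b_j)=\rho(x)/3$. Choose $j$ so that $x$ lies in neither $H_j$ nor $H_{j+1}$. Rule (R2) for the edge $\{b_j,a_{j+1}\}$ gives $2\rho(x)/3=\rho(x)$. Hence $\rho=0$, and $\lambda_x(y)=0$ whenever $x$ and $y$ lie in different blocks.

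It remains to treat a single block $H_j$. Condition (N1) gives $\lambda_{a_j}(b_j)=\lambda_{b_j}(a_j)=0$. Rule (R2) for the triple $\{a_j,b_j,c_j\}$ then gives $\lambda_{a_j}(c_j)=\lambda_{b_j}(c_j)=0$. Rule (R2) with $x=c_j$ and the edges $\{b_j,a_{j+1}\}$ and $\{b_{j-1},a_j\}$ gives $\lambda_{c_j}(b_j)=\lambda_{c_j}(a_j)=0$.

So $\alpha=0$ and $\rho=0$. By (5), $\varphi=\psi$ belongs to $P$. ∎

### 3.5. Conclusion

Identify the vector space $L$ with $E$, and let $\mu$ be its bracket. For $\psi\in P$, the bracket $\mu+\psi$ is the central extension of $Q$ by the cocycle $\theta+\psi$. So there is a morphism
$$\Psi:\mathrm{GL}(E)\times P\to\mathcal L_n,\qquad(s,\psi)\mapsto(\mu+\psi)^s.$$
Let $X$ be the closure of its image. It is irreducible. All its points are nilpotent of class at most 3, because this condition is closed and holds on the image.

By Proposition 7, the derivative of $\Psi$ at $(1,0)$ has image $Z^2(L,L)$. Therefore
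$$\dim Z^2(L,L)\le\dim X\le\dim_\mu\mathcal L_n\le\dim T_\mu\mathcal L_n\le\dim Z^2(L,L).$$
Equality holds throughout. Thus $\mu$ is a smooth point of $\mathcal L_n$, and $X$ is the unique irreducible component through it. This proves part 1.

It also follows that $\Psi$ is a submersion at $(1,0)$. So its image contains a Euclidean neighbourhood of $\mu$ in $\mathcal L_n$.

Suppose that $\mu\in\overline{O(\nu)}$. Then $O(\nu)$ meets this neighbourhood, so $\nu$ is isomorphic to a central extension of $Q$ by $W$. By Lemma 5, $\dim\operatorname{Der}\nu\ge\dim\operatorname{Der}\mu$, and hence $\dim O(\nu)\le\dim O(\mu)$. Every orbit in $\overline{O(\nu)}\setminus O(\nu)$ has dimension strictly less than $\dim O(\nu)$. Therefore $\mu\in O(\nu)$. This proves part 2. ∎
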